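\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,a4wide}

\title{The cone conjecture and degenerations of Calabi--Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\C{\mathbf{C}}
\def\cO{\mathcal{O}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\fX{\mathfrak{X}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PsAut}{PsAut}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\newcommand{\Nef}[1]{\overline{A(#1)}}
\newcommand{\Mov}[1]{\overline{M(#1)}}
\newcommand{\pf}{\noindent{\bf Proof:} }

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}

\begin{document}
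\maketitle

The nef and movable cones of a Calabi--Yau variety record its contractions, fibrations and minimal models. The Morrison--Kawamata cone conjecture \cite{Mor,Kaw,Tot} says that, up to automorphisms and pseudo-automorphisms respectively, both cones are rational polyhedral.

The conjecture is known for surfaces \cite{Ste,Nam,Tot} and abelian varieties \cite{PS12}, and in Morrison's form for hyperk\"ahler manifolds \cite{Mar,AV}. For rationally connected Calabi--Yau pairs, the first threefold cases were treated by Prendergast-Smith \cite{PS09}, and F.~Xu \cite{Xu} has now deduced the general case from the existence of good minimal models. Much less is known for Calabi--Yau varieties in the strict sense. The literature consists mainly of special constructions such as \cite{CO,GLW}, together with Lutz's theorem \cite{Lut} on deformation invariance for threefolds.

In this paper we show that a Calabi--Yau variety inherits the cone conjecture from the boundary of its moduli space. When a Calabi--Yau variety degenerates, the smallest strata of the special fibre are Calabi--Yau varieties of lower dimension, all birational to each other. We call a terminal model of them the {\it centre} of the degeneration. Our main result is the following.

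\begin{theorem}\label{main}
Let $X$ be a $\Q$-factorial Calabi--Yau variety of any dimension with $H^2(X,\cO_X)=0$. Suppose $X$ is the geometric generic fibre of a degeneration with centre $W$. Assume that $H^1(W,\cO_W)=0$, that $W$ satisfies the cone conjecture, and that effective divisors on $W$ have good minimal models. Then:

\quad (1) For every small $\Q$-factorial modification $X'$ of $X$, the cone $\Nef{X'}^+$ has a rational polyhedral fundamental domain for the action of $\Aut(X')$.

\quad (2) There are only finitely many such $X'$ up to isomorphism, and $\Mov{X}^+$ has a rational polyhedral fundamental domain for the action of $\PsAut(X)$.
\end{theorem}

The definitions are in Sections \ref{sect-conj} and \ref{sect-deg}. The theorem assumes nothing about the dual complex of the degeneration, the components of the special fibre, or the automorphisms of $X$. It applies equally to very general fibres, since these are isomorphic to $X$ as abstract schemes. Good minimal models exist when $\dim W\leq 3$, and have been announced in all dimensions (see \cite[Section 1]{Xu}). In particular we get:

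\begin{corollary}
Let $X$ be a $\Q$-factorial Calabi--Yau variety with $H^2(X,\cO_X)=0$ which is the geometric generic fibre of a degeneration. If the centre is a point, a K3 surface, or a Mori dream space of any dimension, then (1) and (2) hold.
\end{corollary}

This falls short of the whole conjecture. It says nothing about varieties which do not degenerate, or about irregular centres. Also, the conclusion is Morrison's form of the conjecture; Kawamata's form needs in addition an abundance statement on $X$.

The proof attaches to each big divisor on $X$ a new limit of $X$ on which a torus acts, and shows that these limits form a bounded family. The key estimate is a maximum principle on the dual complex, applied to a concave function which comes from the cone conjecture for $W$. Serebrennikov's finiteness theorem \cite{Ser} then supplies the automorphisms. The use of multigraded Rees algebras to degenerate Calabi--Yau varieties follows the ideas of Blum--Liu \cite{BL}.

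\section{The cone conjecture}\label{sect-conj}

We work over $\C$. A {\it Calabi--Yau variety} is a projective variety $X$ with canonical singularities and $K_X\sim0$. Suppose $X$ is $\Q$-factorial. We write $\Nef X$ and $\Mov X$ for the closed nef and movable cones in $N^1(X)$, and $D\leq D'$ if $D'-D$ is pseudoeffective. Integral classes are those of Weil divisors. For a convex cone $K$, let $K^+$ be the convex hull of the rational points of its closure, and let $K^e$ be its intersection with the effective cone. We abbreviate ``small $\Q$-factorial modification'' to SQM. Fundamental domains refer to the image of a group in $GL(N^1(X))$.

\begin{conjecture}
The group $\Aut(X)$ has a rational polyhedral fundamental domain on $\Nef X^e$, and $\PsAut(X)$ has one on $\Mov X^e$.
\end{conjecture}

This is Kawamata's form, and it is what we assume of $W$. Morrison's form has $+$ in place of $e$. The two pairs of cones are expected to coincide. We will use two general results.

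\begin{theorem}[Looijenga {\cite[3.8, 4.1, 4.14]{Loo}}]\label{looijenga}
Let $G$ be a group of lattice automorphisms preserving a strictly convex open cone $K$.

\quad (a) If $\Pi_1,\Pi_2\subset K^+$ are rational polyhedral cones, there are only finitely many distinct intersections $g\Pi_1\cap\Pi_2$. Only finitely many $g\in G$ give an intersection meeting $K$.

\quad (b) Suppose the translates of a rational polyhedral cone in $K^+$ cover $K$. Then $G$ has a rational polyhedral fundamental domain on $K^+$. Moreover, if $y$ is a rational linear form positive on $\overline K\setminus0$, the Dirichlet domain
$$\{q\in K^+ : y(gq)\geq y(q)\text{ for all }g\in G\}$$
is rational polyhedral, and its translates cover $K^+$.
\end{theorem}

\begin{theorem}[Serebrennikov {\cite[Theorem D]{Ser}}]\label{serebrennikov}
Let $X$ be a $\Q$-factorial Calabi--Yau variety over an algebraically closed field of characteristic $0$. The numerical classes of big movable Weil divisors of any given volume form finitely many $\PsAut(X)$-orbits.
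\end{theorem}

\section{Degenerations}\label{sect-deg}

Let $C$ be a smooth affine curve and $t$ a function on $C$ with a single simple zero, at $0$. A {\it degeneration} is a projective morphism $\cX\to C$ such that $K_\cX\sim0$, the fibre $\cX_0$ is reduced and reducible, $(\cX,\cX_0)$ is dlt, and the geometric generic fibre $X$ is a Calabi--Yau variety. Put $n=\dim X$. We shrink $C$ around $0$ whenever convenient.

Fix a generator $\Omega$ of $\cO(K_\cX+\cX_0)$. A {\it model} is a normal variety $\cY$, projective over $C$ and birational to $\cX$, on which $\dv\Omega=-(\cY_0)_{\rm red}$. The pair $(\cY,(\cY_0)_{\rm red})$ is then lc, and we call the model dlt if this pair is dlt.

The quasi-monomial valuations of $\C(\cX)$ with log discrepancy $0$ form a cone complex $\Sk$, the {\it skeleton}. It is the cone over the dual complex of any dlt model \cite{NX}. Let $d+1$ be its dimension. On a dlt model the minimal strata are Calabi--Yau varieties of dimension $n-d$, all in one birational class. Each stratum of dimension $n-d+1$ contains one or two of them \cite[4.37, 4.40]{Kol}.

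The {\it centre} $W$ is a $\Q$-factorial terminal model of the minimal strata. Put $\Gamma=\Bir(W)=\PsAut(W)$. Any Calabi--Yau variety birational to $W$ is a birational contraction of $W$. So its $\Q$-Cartier divisors pull back to $W$, uniquely up to $\Gamma$. We leave such pullbacks out of the notation.

From now on we assume the hypotheses of Theorem \ref{main}. Make a finite base change so that $N^1(X)$ is spanned by divisors defined over $\C(C)$. The pair $(\cX,\cX_0)$ remains lc with reduced fibre, and $d$ and $W$ do not change.

Let $\Xi(k)$ be the set of integer-valued $v\in\Sk$ with $v(t)=k$. It is finite, and its cardinality grows like $k^d$ for divisible $k$. Define a {\it chart} to be a full-dimensional convex cone $K\subset\Lambda_\R$, for a lattice $\Lambda$, together with a homogeneous injection $K\to\Sk$ having two properties. First, the {\it height} $v(t)$ is an integral linear function on $K$. Second, a point of $K$ lies in $\Lambda$ exactly when its image is integer-valued. The {\it volume} of a chart is the lattice volume of its slice at height $1$. Counting lattice points shows that charts have dimension at most $d+1$.

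\begin{lemma}\label{charts}
(a) For each $k$, the charts which contain a basis of $\Lambda_\R$ consisting of lattice points of height $k$ have bounded volume.

(b) There is an integer $k_*$ such that every chart whose image contains $\Xi(k_*)$ has dimension $d+1$.
\end{lemma}

\pf (a) Let $P$ be the slice, of dimension $e\geq1$, and let $\Lambda_0$ be the height-zero part of $\Lambda$. By hypothesis $P$ contains a simplex with vertices in $\frac1k\Lambda$. So it contains a fundamental domain for $\frac1{ek}\Lambda_0$. Since $\frac12P+\frac12P=P$, the set $\frac12P$ is covered by translates of a fundamental domain for $\frac1{2ek}\Lambda_0$, one for each point of $P\cap\frac1{2ek}\Lambda$. There are at most $\#\Xi(2ek)$ such points.

(b) Suppose $k$ divides $k'$ and the image of a chart contains $\Xi(k')$. Then it contains $\Xi(k)$. If the subcones spanned by these two sets have the same dimension $e+1$, part (a) bounds the volume of the larger one in terms of $k$. Blichfeldt's inequality then gives $\#\Xi(k')\leq c(k)\,k'^{\,e}$. For $k'$ sufficiently large this forces $e=d$. So it suffices to take $k_*=k_d$, where $1=k_0\mid k_1\mid\cdots\mid k_d$ increases fast enough. \quad QED

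\medskip

By \cite[1.4.3]{BCHM} we may replace $\cX$ by a $\Q$-factorial model on which every element of $\Xi(k_*)$ is a multiple of the order of vanishing along a component of $\cX_0$. This model carries a klt boundary with trivial log canonical class. We fix it for the rest of the paper and write
$$\cX_0=m_1Y_1+\cdots+m_rY_r,\qquad m_1=1.$$
The words ``bounded'' and ``finitely many'' will refer to bounds which depend only on $\cX$ and on other choices fixed once and for all.

\section{Normal bundles of minimal strata}\label{sect-normal}

In this section we bound the normal bundles of minimal strata, uniformly over all dlt models. If $W$ is a point there is nothing to prove.

Choose a full-dimensional rational polyhedral cone $\Sigma$ of linear forms on $N^1(W)$ whose nonzero elements are positive on nonzero pseudoeffective classes. Fix a nonzero rational $y_0\in\Sigma$. Let $\Pi\subset\Mov W^e=\Mov W^+$ be its Dirichlet domain. Since good minimal models exist, every rational polyhedral cone in $\Mov W^e$ is the support of a finite simplicial fan, each cone of which is spanned by basepoint-free divisors on some SQM of $W$ \cite{SC}. We fix such a fan on $\Pi$. Since $H^1(\cO_W)=0$, the group $\Gamma$ acts on $N^1(W)$ with finite kernel.

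For $y\in\Sigma$ and $q\in\Mov W^e$ put
$$f_y(q)=\min_{\gamma\in\Gamma}y(\gamma q).$$
This function is concave and $\Gamma$-invariant. There is a finite set $\Phi\subset\Gamma$ which contains a minimiser for every $q\in\Pi$ and $y\in\Sigma$. Indeed, let $u_i$ and $y_j$ be integral generators of $\Pi$ and $\Sigma$. By Dickson's lemma, only finitely many of the nonnegative integer matrices $(y_j(\gamma u_i))$ are minimal.

\begin{lemma}\label{links}
Let $P$ be an ample $\Q$-divisor on a $\Q$-factorial dlt model. Let $S\subset Y$ be strata of dimensions $n-d$ and $n-d+1$. Put $q=P|_S$, and let $N=S|_S$ be the normal class of $S$ in $Y$. Let $\lambda=y\circ\gamma$ be a linear form with $\lambda(q)=f_y(q)$.

\quad (a) If $Y$ contains a second minimal stratum $S'$, and $q'=P|_{S'}$, then
$$\lambda(N)\leq\bigl(f_y(q)-f_y(q')\bigr)/\ell,$$
where $\ell>0$ depends only on $Y$ and $P$.

\quad (b) Otherwise $\lambda(N)\leq c(y)$, a constant depending only on $W$ and $y$.
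\end{lemma}

\pf By adjunction $(Y,S+S')$ is plt and $K_Y+S+S'\sim0$, where $S'=0$ in case (b). On a small $\Q$-factorialisation of $Y$, run a $(-S)$-MMP with scaling of $P$. It ends with a Mori fibre space \cite[1.3.3]{BCHM}, on which $P-\ell S$ is nef and pulled back from the base for some $\ell>0$. The divisor $S$ is not uniruled, so it is never contracted. On the last model put $a=(P-\ell S)|_S$ and $N'=S|_S$. The negativity lemma gives
\begin{equation}\label{eq-two}
a\leq q-\ell N,\qquad q\leq a+\ell N'.
\end{equation}
By the first inequality, $f_y(a)\leq\lambda(a)\leq f_y(q)-\ell\lambda(N)$. So it is enough to show that $f_y(a)=f_y(q')$ in case (a), and that $f_y(q)\leq f_y(a)+c(y)\ell$ in case (b).

(a) Every nontrivial fibre of a birational step meets $S$. By the connectedness theorem \cite[5.48]{KM} it therefore misses $S'$. So the MMP is an isomorphism near $S'$. On the Mori fibre space $S$ is relatively ample and disjoint from $S'$. Hence the general fibre is $\mathbf P^1$, and $S$ and $S'$ are birational sections. The resulting birational map between them identifies $a$ with $q'$. Finally $\ell$ is the degree of $P$ on the ruling. This ruling is unique, because its base is not uniruled.

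(b) Replace $Y$ by the ample model of $P-(\ell-\delta)S$ for small $\delta>0$. Let $g:Y\to Z$ be the ample model of $P-\ell S$. The inequalities \eqref{eq-two} still hold, and now $S\sim-K_Y$ is $g$-ample. Since $(Y,S)$ is plt with integral discrepancies, the general fibre $F$ is a Fano variety with canonical singularities. By \cite{Bir} the pairs $(F,S|_F)$ are bounded. Fix $b$ such that $bS|_F$ is always very ample.

By Theorem \ref{looijenga}(a), after applying an element of $\Gamma$ we may assume that $a+\delta N'$ lies in the relative interior of one cone of the fan on $\Pi$, for all small $\delta>0$. Let $u_i$ be the generators of this cone. Then $S$ is the ample model of $\sum u_i$, so there are finitely many possibilities for $S$. The same is true of the ample model of $a$.

Suppose first that $\dim F=1$. Then $S\to Z$ has degree $2$. Its involution $\iota\in\Gamma$ fixes the big class $a\in\Pi$. By Theorem \ref{looijenga}(a) there are finitely many possibilities for $\iota$, and hence for $Z$. The discriminant formula for conic bundles says that $-4K_Z-g_*(K_Y^2)=-4K_Z-g_*N'$ is effective. So $A-g_*N'$ is effective for a fixed ample divisor $A$ on $Z$. Both $N'$ and $\iota N'$ are nef over $Z$ on a common resolution, so the negativity lemma gives $N'+\iota N'\leq g^*A$. Choose $\varphi\in\Phi$ minimising for $a$. By \eqref{eq-two},
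$$2f_y(q)\leq y\varphi(q+\iota q)\leq2f_y(a)+\ell\,y\varphi(g^*A),$$
as required.

Now suppose $\dim F\geq2$. Then $S\to Z$ has connected fibres, so $Z$ is the ample model of $a$. Write $N'\equiv\sum c_iu_i$. Here $c_i>0$ unless $u_i$ is pulled back from $Z$. If $u_i$ is nontrivial on $S|_F$, then $c_i$ is bounded, because $N'$ has bounded degree there. The remaining $u_i$ come from a birational model $Z'\to Z$, again one of finitely many. As the class group of $S$ is finitely generated, we get
$$N'\sim N_0+B.$$
Here $N_0$ belongs to a finite set, and $B$ is a Cartier divisor on $Z'$ which is nef over $Z$. Let $B_Z$ be its pushforward to $Z$. We bound $B_Z$ from above using Viehweg's fibre product trick.

Work over a smooth open set $Z^\circ\subset Z$, with complement of codimension at least $2$, over which $g$ is flat and $\mathcal E=g_*\cO_Y(bS)$ is locally free. Let $h$ be the rank of $\mathcal E$. By Kawamata--Viehweg vanishing, $\mathcal E$ has a filtration with quotients $g_*\cO_S(jN')$ for $0\leq j\leq b$. Hence
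\begin{equation}\label{eq-det}
\det\mathcal E\sim cB_Z+G,
\end{equation}
where the integer $c>0$ and the divisor $G$ belong to finite sets.

Let $Y^{(h)}$ be the normalisation of the $h$-fold fibre product of $Y$ over $Z^\circ$, and let $S_1,\dots,S_h$ be the pullbacks of $S$. The inclusion $\det\mathcal E\subset\mathcal E^{\otimes h}$ gives an effective divisor $D\sim b\sum S_i-\det\mathcal E$. Put
$$\Delta=(1-\eta)\sum S_i+\frac\eta bD+(\text{conductor}).$$
The conductor is vertical. I claim that $\Delta$ is klt on the general fibre $F^h$ for small $\eta>0$.

The lc places of $(F^h,\sum S_i)$ are the monomial valuations along the $S_i$, with weights $\alpha_i\geq0$ say. Choose a basis of $H^0(F,bS)$ adapted to the order of vanishing along $S$, with orders $o_1,\dots,o_h$. All $o_j$ are at most $b$, and one of them is $0$. The valuation of $D$ is $\min_\pi\sum\alpha_io_{\pi(i)}$, taken over permutations $\pi$. Averaging over $\pi$ shows that this is less than $b\sum\alpha_i$, which proves the claim. Since $(F,S|_F)$ is bounded, we can choose $\eta$ uniformly.

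Now $K_{Y^{(h)}/Z^\circ}+\Delta$ is $\Q$-linearly equivalent to the pullback of $-hK_Z-\frac\eta b\det\mathcal E$. By weak positivity \cite{Fuj} this last divisor is pseudoeffective. Together with \eqref{eq-det}, this shows that $A-B_Z$ is $\Q$-effective for a fixed ample $A$. Since $B$ is nef over $Z$, the negativity lemma gives $N'\leq N_0+g^*A$. With $\varphi\in\Phi$ minimising for $a$, we conclude from \eqref{eq-two} that
$$f_y(q)\leq f_y(a)+\ell\,y\varphi(N_0+g^*A). \quad\text{QED}$$

These inequalities bound normal classes only from above. Summing them over the dual complex gives bounds in both directions.

\begin{proposition}\label{normal}
For each $m$ there is a bounded subset of $N^1(W)$ with the following property. Let $P$ be an ample $\Q$-divisor on a $\Q$-factorial dlt model. Let $S$ be a minimal stratum, and suppose the components $E_0,\dots,E_d$ through $S$ have multiplicity at most $m$ in the special fibre. Identify $S$ birationally with $W$ so that $P|_S\in\Pi$. Then all the classes $E_i|_S$ lie in the given subset.
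\end{proposition}

\pf Form a graph whose vertices are the minimal strata. A stratum $Y$ of dimension $n-d+1$ is an {\it edge} if it contains two vertices, and a {\it leg} if it contains one. Let $c_Y$ be the reciprocal of the product of the multiplicities of the $d$ components containing $Y$. The special fibre is principal. So at each vertex $S$ the normal classes satisfy
\begin{equation}\label{eq-balance}
\sum_{Y\supset S}c_YN_{S/Y}\equiv0.
\end{equation}
The legs are the facets in the boundary of $\Sk$. The number of integer-valued valuations of height at most $k$ in that boundary is asymptotic to $(\sum_{\rm legs}c_Y)\,k^d/d!$. So $\sum_{\rm legs}c_Y$ does not depend on the model.

Fix $y\in\Sigma$ and put $\kappa=c(y)\sum_{\rm legs}c_Y$, where we take $c(y)\geq0$. At each vertex put $f_S=f_y(P|_S)$ and choose a minimising form $\lambda_S$. For an edge joining $S$ to $S'$ put $J_{S,Y}=c_Y(f_S-f_{S'})/\ell_Y$, so that $J_{S',Y}=-J_{S,Y}$. For a leg put $J_{S,Y}=c(y)c_Y$. Lemma \ref{links} says that
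$$\epsilon_{S,Y}:=J_{S,Y}-c_Y\lambda_S(N_{S/Y})\geq0.$$
By \eqref{eq-balance}, at each vertex we have $\sum_YJ_{S,Y}=\sum_Y\epsilon_{S,Y}$.

Summing over all vertices shows that the $\epsilon_{S,Y}$ add up to $\kappa$. Next sum over the vertices with $f_S>\theta$, for any $\theta$. Edges between two such vertices cancel, and all other terms $J_{S,Y}$ are nonnegative. So each of these terms is at most $\kappa$. Varying $\theta$ gives $|J_{S,Y}|\leq\kappa$ everywhere, and therefore
$$|c_Y\lambda_S(N_{S/Y})|\leq2\kappa.$$

At the given stratum we have $c_Y\geq m^{-d}$, the classes $N_{S/Y}$ are the $E_i|_S$, and we may take $\lambda_S=y\circ\varphi$ with $\varphi\in\Phi$. Apply the estimate to very general $y_1,\dots,y_\rho\in\Sigma$, where $\rho=\dim N^1(W)$. For each of the finitely many choices of $\varphi_j\in\Phi$, the forms $y_j\circ\varphi_j$ are linearly independent. This bounds the classes $E_i|_S$. \quad QED

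\section{A limit with a torus action}\label{sect-limit}

Let $L$ be a Cartier divisor on $\cX$ which is big on $X$. All bounds below are independent of $L$.

Let $M=\Z^r/\Z(m_1,\dots,m_r)$, identified with the group of divisors spanned by $Y_2,\dots,Y_r$. Let $T$ be the torus with character lattice $M$. Put
$$R=\bigoplus_{k\geq0,\ \mu\in M}H^0(\cX,kL+\mu).$$
Let $x_i\in R$ be the canonical section of $Y_i$, normalised so that $\prod x_i^{m_i}=t$.

The ring $R$ is finitely generated. Indeed, if a graded piece lies in none of the ideals $x_iR$, then $kL+\mu$ restricts to an effective class on every $Y_i$. Zariski's lemma then bounds $\mu$ by a constant times $k$. So $R$ is generated by the $x_i$ and by the pieces in a rational polyhedral cone of divisors big over $C$, and \cite[1.1.9]{BCHM} applies.

Replacing $L$ by a multiple, we may assume $R$ is generated in degrees $k\leq1$. Let $\fX=\operatorname{Proj}R$, taken with respect to $k$. It carries an action of $T$, and $\C(\fX)^T=\C(\cX)$. It is projective over the smooth variety $\{\prod x_i^{m_i}=t\}\subset C\times\mathbf A^r$, and its generic fibre is the ample model of $L$ on $X$. Let $X_L$ be the fibre $x_1=\cdots=x_r=0$.

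\begin{lemma}\label{slc}
The family $\fX$ is flat along $X_L$. The fibre $X_L$ is slc, $K_{X_L}\sim0$, and $H^2(X_L,\cO)=0$.
\end{lemma}

\pf The ring $R$ is the section ring of $L$ on a $T$-torsor over the smooth locus of $\cX$. So $\fX$ is normal, and each of its prime divisors comes from one on the torsor. Hence the form
$$\Theta=\Omega\wedge d\log x_2\wedge\cdots\wedge d\log x_r$$
has divisor $-\sum\dv x_i$ on $\fX$. The log discrepancy of a $T$-invariant valuation with respect to $\Theta$ equals that of its restriction to $\C(\cX)$ with respect to $\Omega$. Using an equivariant resolution, we see that $(\fX,\sum\dv x_i)$ is lc and $\fX$ is klt. In particular $\fX$ is Cohen--Macaulay.

An intersection of $r$ Cartier boundary divisors of an lc pair has codimension $r$ \cite[18.22]{FA}. This gives flatness, and adjunction shows that $X_L$ is slc with trivial canonical class. Slc singularities are Du Bois, so $h^2(\cO)$ is constant near $X_L$ \cite{KK}. It vanishes on the generic fibre, which is birational to $X$ and has rational singularities. \quad QED

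\medskip

Let $V$ be the normalisation of a component of $X_L$, and $D_V$ its conductor. Then $(V,D_V)$ is lc, and the residue of $\Theta$ has divisor $-D_V$. Let $M_V\subset M$ be the lattice of weights of rational functions on $V$.

\begin{lemma}\label{components}
The number of components of $X_L$ is bounded. Each $M_V$ has rank $d$ and belongs to a finite set of sublattices of $M$. There is an equivariant birational map from $V$ to $W\times\mathbf G_m^d$. Under this map the residue of $\Theta$ becomes the product of the volume form of $W$ and the invariant form of the torus.
\end{lemma}

\pf At the generic point of the component, $\fX$ is regular with parameters $x_i$. For $\alpha\in\R_{\geq0}^r$ let $w_\alpha$ be the monomial valuation there with weights $\alpha$. Its restriction $v_\alpha$ to $\C(\cX)$ lies in $\Sk$. An invariant valuation is determined by its restriction to $\C(\cX)$ and its values on the $x_i$. So $V$ is determined by $v_{(1,\dots,1)}\in\Xi(\sum m_i)$. This proves the first claim.

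Let $\widetilde M\subset\Z^r$ be the preimage of $M_V$ and $\Lambda$ its dual lattice. Let $n_i\in\Lambda$ be the $i$th coordinate function, and put $n(\alpha)=\sum\alpha_in_i$. For general $\alpha$, the leading monomial $x^\mu$ of an invariant function has $\mu\in\widetilde M$. Conversely, for $\mu\in\widetilde M$ we get an invariant function by dividing $x^\mu$ by a homogeneous unit. It follows that $v_\alpha$ depends only on $n(\alpha)$, that it determines $n(\alpha)$, and that it is integer-valued exactly when $n(\alpha)\in\Lambda$. So the cone spanned by the $n_i$ is a chart.

This chart sends $n_i$ to $\ord_{Y_i}$, so its image contains $\Xi(k_*)$. By Lemma \ref{charts} it has dimension $d+1$ and bounded volume. There are only finitely many lattice polytopes of given dimension and bounded volume up to isomorphism \cite{LZ}. So there are finitely many possibilities for $(\Lambda,n_1,\dots,n_r)$, and hence for $M_V$.

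Finally, for general $\alpha$ the valuation $v_\alpha$ has rational rank $d+1$. It is therefore monomial at a minimal stratum of a dlt model, and its residue field is $\C(W)$. This residue field is also $\C(V)^T$. Taking residues of $\Omega$ and $\Theta$ gives the last claim. \quad QED

\medskip

Write $\C(V)=\C(W)(z^\mu:\mu\in M_V)$. The order of vanishing along an invariant prime divisor of $V$ has the form
$$fz^\mu\mapsto j\ord_G(f)+\lambda(\mu),$$
where $j\geq0$, $G$ is a divisor over $W$, and $\lambda$ is an integral linear form. Its log discrepancy is $j$ times that of $G$, and must equal $0$ or $1$. So there are two cases. If $j=0$, the divisor is a component of $D_V$. Otherwise $j=1$, and $G$ is a divisor {\it on} $W$, because $W$ is terminal.

We can now describe $V$ by a concave function, in the manner of \cite{AH}. Let $\Delta_V$ be the moment polytope of $\cO(1)$. Choose a homogeneous rational section of $\cO(1)$, so that $\Delta_V$ lies in $M_V\otimes\R$. For rational $\mu\in\Delta_V$, let $Q(\mu)$ be the smallest $\Q$-divisor on $W$ such that $\dv f+kQ(\mu)\geq0$ for every section $fz^{k\mu}$ of every $\cO(k)$. The coefficients of $Q$ are concave piecewise linear functions on $\Delta_V$. By the last paragraph,
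$$H^0(V,\cO(k))_{k\mu}=H^0(W,\lfloor kQ(\mu)\rfloor).$$
The class of $Q(\mu)$ lies in $\Mov W^e$, and it is big if $\mu$ is an interior point.

Each face $F$ of $\Delta_V$ defines a normal subvariety $V_F\subset V$, namely the Proj of the ring of sections with weights in $F$. The components of $D_V$ are the $V_F$ for those facets $F$ on whose interior $Q$ is big.

\begin{lemma}\label{conductor}
The primitive normal vectors of the facets which correspond to components of $D_V$ belong to a finite set.
\end{lemma}

\pf Let $p$ be the primitive inner normal of such a facet, viewed as an element of $\Lambda$ of height $0$. Consider the generic point of the corresponding double locus of $X_L$, and let $\mathfrak m$ be its maximal ideal in $\fX$. There $\fX$ is a deformation of a node. So after completion and an extension of the residue field it has an equation $\xi_1\xi_2=g$, with $g\in(x_1,\dots,x_r)$.

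Choose a homogeneous $\xi\in\mathfrak m$ which restricts to a uniformiser of $V$ along the given divisor. Adjoin $\mathfrak m/\xi$ and the $x_i/\xi^2$ to the local ring. The equation shows that along the transform of the divisor in $V$, the result is regular with parameters $\xi$ and $x_i/\xi^2$. It also shows that $\Theta$ has a simple pole along each of these $r+1$ divisors.

So for $0\leq2\beta\leq\min\alpha_i$, the monomial valuation with values $\alpha_i$ on $x_i$ and $\beta$ on $\xi$ restricts to a point of $\Sk$. The argument of Lemma \ref{components} shows that the points $n(\alpha)-\beta p$ form a chart in $\Lambda_\R$. By Lemma \ref{charts}(a) it has bounded volume. It contains the points $n_i$ and $2\sum n_i-p$, so $p$ is bounded. \quad QED

\section{Boundedness of the limits}\label{sect-bounded}

The slopes of $Q$ turn out to be normal classes of minimal strata, so Proposition \ref{normal} controls them.

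\begin{lemma}\label{slopes}
There is a fixed rational polyhedral cone $\Pi'\subset\Mov W^e$ such that, after changing the identification $\C(V)^T\cong\C(W)$ by an element of $\Gamma$:

\quad (a) $Q(\Delta_V)\subset\Pi'$;

\quad (b) the linear parts $M_V\to N^1(W)$ of $Q$ belong to a finite set;

\quad (c) the primitive normals of all facets of $\Delta_V$ belong to a finite set.
\end{lemma}

\pf Let $\mu$ be a general rational point of $\Delta_V$, and let $N$ be the linear part of $Q$ at $\mu$. We first show that if $Q(\mu)\in\Pi$, then $N$ belongs to a finite set.

The GIT quotient $W_\mu$ of $V$ at $\mu$ is the ample model of $Q(\mu)$, so it is one of finitely many contractions of $W$. The conductor is unstable, and $\mathbf G_m^d$ acts freely at general points of all other invariant divisors. So over a smooth open set $W^\circ\subset W_\mu$ with complement of codimension at least $2$, the quotient map is a principal bundle $V^\circ\to W^\circ$, and $V^\circ$ is open in $X_L$. By Luna's slice theorem, $\fX$ is equivariantly \'etale-equivalent to $V^\circ\times\mathbf A^r$ along $V^\circ$.

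Choose a set $\sigma$ of $d+1$ indices such that the $n_i$ with $i\in\sigma$ are independent. For small rational $\epsilon>0$, let $\cY$ be the ample model over $C$ of
$$L+\mu+\epsilon\sum_{j\notin\sigma}Y_j,$$
where $\mu$ is now viewed in its original position in $M_\Q$. Then $\cY$ is a model, and it is a GIT quotient of $\fX$. Consider the quotient of the locus where $x_j\neq0$ for all $j\notin\sigma$. It shows that $\cY$ contains $W^\circ$ as a locally closed stratum, along which $\cY$ is toroidal with cone spanned by the $n_i$ for $i\in\sigma$.

The monomials along $W^\circ$ are the functions $x^\nu/f$, with $\nu\in\widetilde M$ and $f$ a local unit of weight $\nu$ along $V^\circ$. So the line bundle which they generate has class $-N(\nu)$. The polarisation of $\cY$ restricts to $Q(\mu)$ on $W^\circ$. Its pullback to $W$ is therefore at most $Q(\mu)$, by the negativity lemma. It is also at least $Q(\mu)$, as we see from the sections of weight $\mu$ multiplied by powers of the $x_j$ for $j\notin\sigma$.

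Fix a projective toric resolution of each of the finitely many possible cones. Take a $\Q$-factorial dlt modification of $\cY$ which agrees with this resolution along $W^\circ$. It has a minimal stratum $S$ over $W^\circ$, lying on components of bounded multiplicity. Over $W^\circ$ their restrictions to $S$ are $N(\nu_0),\dots,N(\nu_d)$, where $\nu_0,\dots,\nu_d$ is one of finitely many bases of $\widetilde M$.

Apply Proposition \ref{normal} to ample divisors tending to the pullback of the polarisation. Their restrictions to $S$ tend to the big class $Q(\mu)\in\Pi$. By Theorem \ref{looijenga}(a), they are eventually moved into $\Pi$ by elements of a fixed finite subset of $\Gamma$. So the integral classes $N(\nu_i)$ are bounded on $W_\mu$. As $N$ is pulled back from $W_\mu$, it belongs to a finite set, as claimed.

It follows that the gradients of the concave function $f_{y_0}\circ Q$ belong to a finite set. So this function has a bounded number of domains of linearity. A form $y_0\circ\gamma$ which is minimising at an interior point of such a domain is minimising on all of it. Hence $Q$ maps each domain into a single translate of $\Pi$. The translates belonging to adjacent domains share a big class. Theorem \ref{looijenga}(a) now gives (a), and then (b).

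For (c), by Lemma \ref{conductor} we need only consider a facet $F$ on which $Q$ is not big. Take a general $\mu\in F$. The smallest face of $\Pi'$ containing $Q(\mu)$ has no big classes. Let $\lambda$ be a linear form, from a finite list, which is nonnegative on $\Pi'$ and vanishes exactly on that face. Near $\mu$, the affine function $\lambda\circ Q$ is zero on $F$ and positive inside $\Delta_V$. Its linear part is therefore a normal to $F$, and it lies in a finite set by (b). \quad QED

\begin{lemma}\label{summands}
There are basepoint-free Cartier divisors $H_1,\dots,H_s$ on $V$, with $s$ bounded, such that $\cO(1)$ is numerically a positive rational combination of the $H_i$, and $H=\sum H_i$ is ample of bounded volume. The data $(V,D_V,H_1,\dots,H_s)$ form a bounded family.
\end{lemma}

\pf Fix a fan on $\Pi'$ as in Section \ref{sect-normal}. For a divisor $G$ on $W$ with class in $\Pi'$, and a valuation $v$ of $\C(W)$, write $v[G]$ for the value of $v$ on the transform of $G$ on an SQM where it is nef. This is linear in $G$ over each cone of the fan. If $G$ is integral and divisible by a suitable fixed integer, the minimum of $v$ on $H^0(W,G)$ is $-v[G]$. Here we use $H^1(\cO_W)=0$.

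Subdivide $\Delta_V$ so that $Q$ is affine on each cell and maps it into one cone of the fan. By Lemma \ref{slopes} we can do this with a bounded number of cells, whose normals lie in a finite set. For an oriented edge $e$, let $\nu_e$ be its primitive direction and let the $\Q$-divisor $N_e$ be the derivative of $Q$ along $\nu_e$.

Consider all ways of assigning a pair $(\mu_x,q_x)\in(M_V\otimes\R)\times N^1(W)$ to each vertex $x$, subject to three conditions. First, $\mu_{x_0}=0$ for a chosen vertex $x_0$. Second, along each edge $e$ the pair changes by $\ell_e\cdot(\nu_e,N_e)$ for some $\ell_e\geq0$. Third, $q_x$ lies in the smallest cone of the fan containing $Q(x)$. These assignments form a strictly convex rational polyhedral cone, one of finitely many. The assignment $(x-x_0,Q(x))$ is a rational point of it. Write this point as a positive rational combination of sufficiently divisible integral points, taken from a fixed finite set.

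Take one of these integral points. Lift the $q_x$ to divisors $G_x$ which change by exactly $\ell_eN_e$ along each edge. This is consistent, because $Q$ is affine on each $2$-cell. Let $\mathfrak h\subset\C(V)$ be the linear system spanned by the spaces $H^0(W,G_x)z^{\mu_x}$. For an invariant valuation $w(fz^\mu)=v(f)+\lambda(\mu)$ we have
\begin{equation}\label{eq-min}
w(\mathfrak h)=\min_x\bigl(\lambda(\mu_x)-v[G_x]\bigr).
\end{equation}
Along an edge $e$ the expression in brackets changes by $\ell_e\delta_e(w)$, where $\delta_e(w)$ does not depend on the assignment.

For the original assignment this expression comes from a convex function on $\Delta_V$, namely the least normalised value of $w$ on sections of given weight. So some vertex $x(w)$ can be reached from every vertex by a path along which $\delta_e(w)\leq0$. Therefore the minimum in \eqref{eq-min} is attained at $x(w)$ for {\it every} assignment, and $w(\mathfrak h)$ is linear in the assignment.

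On an equivariant resolution of $V$, our linear systems define basepoint-free divisors $H_i$. By linearity, a positive combination of them is $\Q$-linearly equivalent to the pullback of $\cO(1)$. Each $H_i$ is then trivial on the curves contracted to $V$, so it descends to $V$. It also follows that $H$ is ample.

To bound the volume, let $(\mu_x,G_x)$ now be the assignment belonging to $H$. Fix a maximal cell, with linear part $N$, and a vertex $x$ of it. For a prime divisor $G$ on $W$, take $v=\ord_G$ and let $\lambda$ be the coefficient of $G$ in $N$. For this valuation we can take $x(w)=x$. So every section $fz^\mu$ of $kH$ satisfies
\begin{equation}\label{eq-vol}
\dv f+kG_x+N(\mu-k\mu_x)\geq0.
\end{equation}
The weight $\mu$ lies in $k$ times a bounded polytope, and the divisor in \eqref{eq-vol} has degree $O(k)$ on $W$. Thus $h^0(kH)=O(k^n)$, with a bounded constant.

Finally $(V,D_V)$ is lc with $K_V+D_V\sim0$. By vanishing and Castelnuovo--Mumford regularity, $(n+2)H$ is very ample. This gives boundedness. \quad QED

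\medskip

It remains to put the components back together. Let $\nu:\coprod V\to X_L$ be the normalisation. List the divisors of Lemma \ref{summands} for all components as $H_1,\dots,H_s$, each extended by zero, and let $H$ be their sum.

\begin{lemma}\label{gluing}
There are only finitely many possibilities for the lattice
$$I=\Bigl\{c\in\Z^s:\ \sum c_i\,c_1(H_i)\in\nu^*H^2(X_L,\Z)\Bigr\}.$$
\end{lemma}

\pf The variety $X_L$ is the quotient of $\coprod V$ by the equivalence relation generated by an involution $\tau$ of the normalised conductor \cite[5.3]{Kol}. This involution is $T$-equivariant and preserves $\cO(1)$ with its linearisation.

First we show that $\tau$ is bounded. Suppose it maps $V_F$ to $V'_{F'}$. It induces an element $\gamma\in\Gamma$ matching the restrictions to these facets of the two functions $Q$. These take big values in $\Pi'$, so $\gamma$ lies in a finite set by Theorem \ref{looijenga}(a). Identify the function fields of the two divisors by $\tau$, and choose an open subset of the facet lying in a single cell of each subdivision. The estimate \eqref{eq-vol} holds on $V_F$ for both $H$ and $\tau^*H$, with the same valuations and the same $N$. So it holds for their sum. Hence $H+\tau^*H$ has bounded volume on $V_F$, and the graph of $\tau$ has bounded degree.

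The map $\tau$ sends faces to faces. Its restrictions generate a groupoid of isomorphisms between the varieties $V_F$, where $F$ now runs over all faces. The graphs of these isomorphisms make up the equivalence relation. The number of faces is bounded. The group $G_F$ of elements of the groupoid taking $V_F$ to itself acts over $X_L$, so it is finite. I claim that its order is bounded.

Choose a finitely generated field $\Bbbk_0$ over which $\cX$, the $Y_i$, and a set of divisors spanning $N^1(X)$ are defined. We may always take $L$ to be a combination of these divisors. Then $X_L$ is defined over $\Bbbk_0$. The components, their faces and $\tau$ are defined over an extension $\Bbbk$ of bounded degree, and hence so is every element of $G_F$.

The normal variety $V_F$ is an lc centre of a bounded pair, so it is bounded. It is dominated by the product of $W$ and a torus, so its Picard group is finitely generated, with bounded rank and torsion. By Minkowski's bound, a subgroup of bounded index in $G_F$ fixes the class of $H$. After a further extension of bounded degree, $H|_{V_F}$ is defined over $\Bbbk$. This subgroup then embeds in $PGL_N(\Bbbk)$ with $N$ bounded. Finite subgroups of such groups have bounded order \cite{Serre}, which proves the claim.

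So every element of the groupoid is a composite of boundedly many restrictions of $\tau$. The equivalence relation therefore varies in a bounded family, and so do the reduced fibre powers of $\coprod V$ over $X_L$ up to any fixed order. By cohomological descent, the first few of these and the maps between them determine $\nu^*H^2(X_L,\Z)$. In a bounded family only finitely many topological types of such diagrams, marked by the classes $c_1(H_i)$, occur. \quad QED

\section{Nef and movable cones}

We now lift the divisors from $X_L$ to $X$.

\begin{theorem}\label{decomposition}
There is a constant $v_0$ with the following property. Let $L$ be a big rational class on $X$, with ample model $X'$. Then there are nef Cartier divisors $A_j$ on $X'$ such that $L$ is numerically a positive combination of the $A_j$ on $X'$, and $A=\sum A_j$ is ample with $A^n\leq v_0$.
\end{theorem}

\pf By Lemma \ref{summands} we have $\nu^*\cO(1)\equiv\sum c_iH_i$ with all $c_i$ positive and rational. The vector $c$ lies in $I_\Q\cap\R^s_{\geq0}$. By Lemma \ref{gluing} this cone is one of finitely many. So $c$ is a positive combination of a bounded number of bounded vectors in $I\cap\Z^s_{\geq0}$.

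Since $H^2(X_L,\cO)=0$, the exponential sequence shows that each of these vectors comes from a line bundle $A_j$ on $X_L$. Pulling back to the normalisation, we see that each $A_j$ is nef, that $\cO(1)$ is numerically a positive combination of them, and that their sum is ample of bounded degree.

Restrict $\fX$ to the formal arc $x_1=\cdots=x_r$. This gives a flat projective family with special fibre $X_L$. Its geometric generic fibre is $X'$, up to an extension of algebraically closed fields, which does not change the N\'eron--Severi group. Again because $H^2(X_L,\cO)=0$, the $A_j$ extend over the formal completion. By Grothendieck's existence theorem they extend over the family. Nefness, ampleness, numerical relations and intersection numbers all pass to the generic fibre. \quad QED

\medskip

\noindent{\bf Proof of Theorem \ref{main}:} Let $L$ be a rational class in the interior of $\Mov X$. Its ample model $X'$ is a small modification of $X$. So the divisor $A$ of Theorem \ref{decomposition} is a big movable Weil divisor on $X$, whose volume is an integer at most $v_0$. By Theorem \ref{serebrennikov}, the classes $A$ obtained in this way form finitely many $\PsAut(X)$-orbits.

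The class $A$ determines $X'$. There are only finitely many nef Cartier classes $B$ on $X'$ for which $A-B$ is also nef. Let $U_A\subset\Nef{X'}$ be the rational polyhedral cone which they span. By Theorem \ref{decomposition} it contains $L$.

Let $U$ be the sum of the cones $U_A$ over a set of orbit representatives. The translates of $U$ contain every rational point in the interior of $\Mov X$. By Theorem \ref{looijenga}(a) they are locally finite there, so they cover the interior. Theorem \ref{looijenga}(b) then gives a rational polyhedral fundamental domain on $\Mov X^+$. Every SQM of $X$ is the ample model of some $L$, and hence of some $A$. So there are finitely many SQMs up to isomorphism. This proves (2).

Finally fix an SQM $X'$ and let $L$ run over its rational ample classes. The corresponding classes $A$ are ample on $X'$. A pseudo-automorphism which takes one ample class to another is an automorphism, so these classes form finitely many $\Aut(X')$-orbits. The argument of the last paragraph, applied to the ample cone of $X'$, proves (1). \quad QED

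\small
\begin{thebibliography}{99}

\bibitem{AH} K.~Altmann and J.~Hausen. Polyhedral divisors and algebraic torus actions. {\it Math. Ann.} 334 (2006).

\bibitem{AV} E.~Amerik and M.~Verbitsky. Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} 50 (2017).

\bibitem{Bir} C.~Birkar. Singularities of linear systems and boundedness of Fano varieties. {\it Ann. of Math.} 193 (2021).

\bibitem{BCHM} C.~Birkar, P.~Cascini, C.~Hacon and J.~McKernan. Existence of minimal models for varieties of log general type. {\it J. Amer. Math. Soc.} 23 (2010).

\bibitem{BL} H.~Blum and Y.~Liu. Valuative independence for Calabi--Yau varieties. arXiv:2604.27890.

\bibitem{CO} S.~Cantat and K.~Oguiso. Birational automorphism groups and the movable cone theorem for Calabi--Yau manifolds of Wehler type via universal Coxeter groups. {\it Amer. J. Math.} 137 (2015).

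\bibitem{Fuj} O.~Fujino. Notes on the weak positivity theorems. {\it Adv. Stud. Pure Math.} 75 (2017).

\bibitem{GLW} C.~Gachet, H.-Y.~Lin and L.~Wang. Nef cones of fiber products and an application to the cone conjecture. {\it Forum Math. Sigma} 12 (2024).

\bibitem{Kaw} Y.~Kawamata. On the cone of divisors of Calabi--Yau fiber spaces. {\it Internat. J. Math.} 8 (1997).

\bibitem{Kol} J.~Koll\'ar. {\it Singularities of the minimal model program.} Cambridge, 2013.

\bibitem{FA} J.~Koll\'ar et al. {\it Flips and abundance for algebraic threefolds.} Ast\'erisque 211 (1992).

\bibitem{KK} J.~Koll\'ar and S.~Kov\'acs. Log canonical singularities are Du Bois. {\it J. Amer. Math. Soc.} 23 (2010).

\bibitem{KM} J.~Koll\'ar and S.~Mori. {\it Birational geometry of algebraic varieties.} Cambridge, 1998.

\bibitem{LZ} J.~Lagarias and G.~Ziegler. Bounds for lattice polytopes containing a fixed number of interior points in a sublattice. {\it Canad. J. Math.} 43 (1991).

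\bibitem{Loo} E.~Looijenga. Discrete automorphism groups of convex cones of finite type. {\it Compos. Math.} 150 (2014).

\bibitem{Lut} W.~Lutz. The Morrison cone conjecture under deformation. Preprint, 2024.

\bibitem{Mar} E.~Markman. A survey of Torelli and monodromy results for holomorphic-symplectic varieties. In {\it Complex and differential geometry}, Springer, 2011.

\bibitem{Mor} D.~Morrison. Compactifications of moduli spaces inspired by mirror symmetry. {\it Ast\'erisque} 218 (1993).

\bibitem{Nam} Y.~Namikawa. Periods of Enriques surfaces. {\it Math. Ann.} 270 (1985).

\bibitem{NX} J.~Nicaise and C.~Xu. The essential skeleton of a degeneration of algebraic varieties. {\it Amer. J. Math.} 138 (2016).

\bibitem{PS09} A.~Prendergast-Smith. The cone conjecture for some rational elliptic threefolds. arXiv:0910.5888.

\bibitem{PS12} A.~Prendergast-Smith. The cone conjecture for abelian varieties. {\it J. Math. Sci. Univ. Tokyo} 19 (2012).

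\bibitem{Ser} D.~Serebrennikov. Constructible properties of minimal models. arXiv:2611.25693.

\bibitem{Serre} J.-P.~Serre. Bounds for the orders of the finite subgroups of $G(k)$. In {\it Group representation theory}, EPFL Press, 2007.

\bibitem{SC} V.~Shokurov and S.~Choi. Geography of log models: theory and applications. {\it Cent. Eur. J. Math.} 9 (2011).

\bibitem{Ste} H.~Sterk. Finiteness results for algebraic K3 surfaces. {\it Math. Z.} 189 (1985).

\bibitem{Tot} B.~Totaro. The cone conjecture for Calabi--Yau pairs in dimension 2. {\it Duke Math. J.} 154 (2010).

\bibitem{Xu} F.~Xu. On the cone conjecture and boundedness of rationally connected pairs. arXiv:2612.18546.

\end{thebibliography}
\end{document}
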